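# The optimal query time of dynamic range reporting in one dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Mortensen, Pagh and Pătraşcu (2005) maintain a set of $w$-bit integers with update time $O(\log w)$ and range-reporting time $O(\log\log w)$. They conjectured that their solution is optimal. We prove that update time $t_u$ forces query time $t_q=\Omega(\log(\log w/\log t_u))$ in the randomized cell-probe model. This matches their trade-off for every $t_u\ge\log w$. We also prove $t_ut_q=\Omega(\log w)$.

The same method gives tight bounds for two static problems. Monotone minimal perfect hashing with $o(\log w)$ query time needs $(1-o(1))\,n\log w$ bits. Weak prefix search with $s\ge\log^4w$ bits per key takes time $\Theta(1+\log(\log w/\log s))$.

## 1. Previous work and results

Keys, addresses and cells have $w$ bits, and $w$ is sufficiently large. Logarithms are binary. Lower bounds hold in the cell-probe model with free shared random coins. Upper bounds hold on the word RAM.

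### 1.1 Dynamic range reporting

The problem is to maintain a set of integers under updates and, given an interval, to report an element in it or say that it is empty.

The static problem takes constant time and linear space [1]. For the dynamic problem, Mortensen, Pagh and Pătraşcu [8] achieve, for every $\log w\le t_u\le w$, update time $O(t_u)$ and query time
$$O\big(1+\log(\log w/\log t_u)\big).$$
Their evidence for optimality was a bit-probe lower bound for a different problem, the greater-than function.

To my knowledge, no superconstant lower bound was known for randomized structures. The predecessor lower bounds [10, 11] do not apply, since they hold already in the static setting. A recent $\Omega(\log\log\log n)$ bound for linear-space dynamic dictionaries [14] covers only deterministic structures.

We allow only insertions and ask only whether an interval is empty. A structure has *parameters* $(n,t_u,t_q)$, where $t_u\ge2$ and $t_q\ge1$, if the following hold on every fixed sequence of at most $n$ insertions followed by one query:

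- the insertions make at most $nt_u$ cell writes in total, in expectation;
- the query makes at most $t_q$ probes in expectation;
- the answer is wrong with probability at most $1/3$.

Space is unrestricted, and insertions may read cells for free.

**Theorem 1.** Let $2^{\sqrt w}\le n\le 2^{w/2}$. Every range-emptiness structure with parameters $(n,t_u,t_q)$ satisfies

(a) $t_q=\Omega(\log(\log w/\log t_u))$;

(b) $t_ut_q=\Omega(\log w)$.

For (a), the lower limit on $n$ can be relaxed to $2^{\log^3w}$.

By (a), the query time of [8] is optimal for every $t_u\ge\log w$. In particular, update time $(\log w)^{O(1)}$ forces query time $\Omega(\log\log w)$, and constant query time forces update time $w^{\Omega(1)}$.

By (b), query time $O(\log\log w)$ forces update time $\Omega(\log w/\log\log w)$. I do not close the remaining $\log\log w$ factor in the update time.

### 1.2 Two static problems

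A *monotone minimal perfect hash function* (MMPHF) returns the rank of each of $n$ given keys, and may return anything on other inputs. Belazzougui, Boldi, Pagh and Vigna [3] gave two constructions: $O(n\log w)$ bits with constant time, and $O(n\log\log w)$ bits with time $O(\log w)$. The second space bound is optimal regardless of time [2, 7]. These results leave open whether small space and fast queries can be combined.

**Theorem 2.** For every $\eta\in(0,1)$ there is $c>0$ such that, for $2^{w^\eta}\le n\le2^{w/2}$, every randomized, always correct MMPHF making at most $c\log w$ probes has expected size at least $(1-\eta)n\log w$ bits on some input. Conversely, $n\log w+O(n\log\log w)$ bits suffice for constant time.

Thus the first construction of [3] has optimal space for its time, and the second has optimal time for its space.

In *weak prefix search*, the query is promised to be a prefix of some key, and the answer is the rank interval of the keys with that prefix. The known bounds [4] are time $O(\log w)$ with the optimal $O(n\log w)$ bits, and constant time with $O(nw^{1/c}\log w)$ bits for any fixed $c$.

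**Theorem 3.** Let $\log^4w\le s\le w$ and $2^{\log^3w}\le n\le2^{w/2}$. With $O(ns)$ bits, the optimal worst-case time for weak prefix search is $\Theta(1+\log(\log w/\log s))$.

### 1.3 Techniques

Belazzougui, Boldi and Vigna [5] treat a search as the task of finding one number: the depth of the trie node at which the query exits. They attach this number as a *hint* to a few selected prefixes. A query that finds a hint can search a much shorter interval of depths.

We use such hints in the upper bound of Theorem 3, and one step in the proof of Theorem 1 resembles them. Suppose a fast range query probes a cell that is specific to the place where its key branches off the trie. We attach a depth hint to that *cell* and obtain a fast algorithm for finding depths (Lemma 6). No such algorithm exists (Lemma 5). We then show that without such cells, an insertion must write many cells in order to be noticed.

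The hard forest and the heavy/light distinction in Lemma 5 are adapted from Pătraşcu and Thorup [10, 11]. Our reweighting proof gives the very small success probabilities needed here. We also use epochs [6], cell sampling [9] and average encoding [12]. The comparison of inserted keys with fresh ones is in the spirit of the buffering lower bound of Verbin and Zhang [13].

## 2. An information lemma

We use two standard entropy bounds.

- A random list of $s$-bit items with expected length $\mu$ has entropy at most $1+(s+1)\mu$.
- A random subset of $[F]$ with expected size at most $\mu\le F/2$ has entropy at most $\mu\log(3F/\mu)$.

**Lemma 4.** Let $Y_1,\dots,Y_N$ be independent given $U$. Let $D$ be any discrete random variable, and let $J\in[N]$ be uniform and independent of all these.

(i) Redraw $Y_J$ independently from its law given $(U,J)$, keeping $D$ unchanged. This changes the law of $(U,D,J,Y_J)$ by at most $\sqrt{H(D\mid U)/N}$ in total variation.

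(ii) Suppose each $Y_i$ consists of a *head* and *chunks* $z_1,\dots,z_m$, and the chunks are independent given $U$ and the head. Let $e\in[m-1]$ be uniform and independent. Consider the tuple $(U,D,J,e,\mathrm{head},z_1,\dots,z_{e+1})$, with head and chunks taken from $Y_J$. Its Kullback–Leibler divergence from the same tuple with $z_{e+1}$ redrawn is at most
$$\frac{H(D\mid U)}{N(m-1)}.$$

*Proof.* Independence gives $\sum_iI(Y_i;D\mid U)\le H(D\mid U)$. The divergence between the two laws in (i) is the average of these terms, so Pinsker's inequality gives (i).

The divergence in (ii) is the average, over $i$ and $e$, of $I(z_{e+1};D\mid U,\mathrm{head},z_1,\dots,z_e)$. By the chain rule, the sum over $e$ is at most $I(Y_i;D\mid U)$. ∎

## 3. Finding a depth is hard

### The forest

Fix integers $h\ge2$, $R\ge1$, $A\ge w^{30}$ and $N_0\ge1$, with $L=h^R\le w$. Fix finite distributions $\Sigma_1,\dots,\Sigma_L$ of *symbols*.

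A *prefix of depth $d$* is a sequence $(\alpha,\sigma_1,\dots,\sigma_d)$, where $\alpha\in[N_0]$ is a *tag*. A *word* is a prefix of depth $L$. To *complete* a prefix is to append independent symbols $\sigma_i\sim\Sigma_i$, up to depth $L$ unless stated otherwise. We write $\sqsubseteq$ for prefix order, and $\mathbb E_{y\sqsupseteq z}$ for expectation over a completion $y$ of $z$.

An *$(h,R,A)$-forest* has levels $0,\dots,R$. Each node $v$ has an interval $I_v$ and a prefix $x_v$, its *label*.

- There is one root per tag. Its label is the tag and its interval is $[L]$.
- Each node $v$ on level $j-1$ has $A^{2^{R-j}}$ children, generated independently.
- A child $u$ of $v$ chooses $I_u$ uniformly among the $h$ equal consecutive parts of $I_v$. Its label is a completion of $x_v$ to depth $\min I_u-1$ if $j<R$, and to depth $\min I_u$ if $j=R$.

Level $j$ has $N_j=N_0A^{2^R-2^{R-j}}$ nodes. Define
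$$S=AN_R/w^{30},\qquad \beta(h,R,t)=\Pr[\mathrm{Bin}(R,1-1/h)\le t].$$

**Lemma 5.** Let $T$ be such a forest, and let $\kappa$ be coins independent of $T$. Let $M$ be a memory with $2w$-bit cells, arbitrarily correlated with $(T,\kappa)$. Suppose $M$ differs from a *blank* memory determined by $\kappa$ in at most $S$ cells in expectation.

Independently choose a uniform leaf $\lambda$ and a completion $y$ of $x_\lambda$. An algorithm that sees $(\kappa,y)$ and makes at most $t$ probes to $M$ outputs the depth of $x_\lambda$ with probability at most $\beta(h,R,t)+w^{-3}$.

*Proof.* Let $v_0,\dots,v_R=\lambda$ be the path to $\lambda$, and let $d$ be the depth of $x_\lambda$. At each level we make a guess about the next interval on this path. Each wrong guess will eliminate one probe.

Put $B=w^{10}$ and $\delta=4w^{-4}$. For $1\le j<R$ put $\rho_j=N_{j+1}/(BS)$ and $\theta_j=\rho_j/B$. Put $\rho_R=\theta_R=1$. Since $N_{j+1}^2=B^3SN_j$,
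$$\rho_jS=N_j/\theta_j=N_{j+1}/B\qquad(1\le j<R).\tag{1}$$
Let the sample $X_j$ contain each address with probability $\rho_j$, independently of everything else.

**Step 1: construction.** We define sets $C_0\subseteq C_1\subseteq\cdots$ of *published* addresses. We also define weights $W_j(u,y)$ for nodes $u$ on level $j$ and words $y\sqsupseteq x_u$. Start with $C_0=\emptyset$ and $W_0=1$. Let $a_j(y)$ be the first address outside $C_j$ probed on input $y$, or $\bot$ if there is none.

Let $v$ be on level $j-1$ and let $z\sqsupseteq x_v$. Call an address $c$ *heavy for $(v,z)$* if
$$\mathbb E_{y\sqsupseteq z}\big[W_{j-1}(v,y)\,\mathbf 1\{a_{j-1}(y)=c\}\big]\ge\theta_j.$$

Define the *guess* $\gamma_j(v,y)$ as follows. If $a_{j-1}(y)=\bot$, it is the algorithm's output. Otherwise it is the least depth of a prefix $z$, with $x_v\sqsubseteq z\sqsubseteq y$, such that $a_{j-1}(y)$ is heavy for $(v,z)$. It is $\infty$ if there is no such $z$.

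To obtain $C_j$, add $X_j$ to $C_{j-1}$. Also add, for every level-$j$ node $u$ with parent $v$, all addresses heavy for some $(v,z)$ with $x_v\sqsubseteq z\sqsubseteq x_u$. Finally, set
$$W_j(u,y)=W_{j-1}(v,y)\cdot\begin{cases}\mathbf 1\{a_{j-1}(y)\in X_j\}/\rho_j&\text{if }a_{j-1}(y)\ne\bot\text{ and }\gamma_j(v,y)>\max I_u,\\1&\text{otherwise.}\end{cases}$$

Let $D_j$ list the nonblank cells of $C_j$ with their contents. The *view* $V_j$ consists of $\kappa$, the samples $X_1,\dots,X_j$, levels $0,\dots,j$ of $T$, and $D_j$. Replaying the construction shows that $V_j$ determines $C_i$, its contents, $a_i$, $W_i$ and $\gamma_{i+1}$ for all $i\le j$.

**Step 2: the weights are concentrated.** Fix $(T,\kappa,M)$. For a fixed path and word, the weights form a martingale of mean 1 with respect to the samples.

Write $\overline W_j(u,z)=\mathbb E_{y\sqsupseteq z}W_j(u,y)$. We claim that if $j<R$ and $z\sqsupseteq x_u$ has depth at most $\max I_u$, then
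$$\mathbb E\,\big|\overline W_j(u,z)-1\big|\le\sqrt{j/B}\le\delta.\tag{2}$$
Let $v$ be the parent of $u$. Then
$$\overline W_j(u,z)-\overline W_{j-1}(v,z)=\sum_c\mu_c\big(\mathbf 1\{c\in X_j\}/\rho_j-1\big),$$
where
$$\mu_c=\mathbb E_{y\sqsupseteq z}\big[W_{j-1}(v,y)\,\mathbf 1\{a_{j-1}(y)=c,\ \gamma_j(v,y)>\max I_u\}\big].$$
If $\mu_c>0$, the definition of the guess shows that $c$ is not heavy for $(v,z)$. Hence $\mu_c<\theta_j$.

Given the earlier samples, the increment therefore has variance at most $\sum_c\mu_c^2/\rho_j\le\overline W_{j-1}(v,z)/B$. This has expectation $1/B$. The same bound applies at every ancestor of $u$, and summing the variances proves (2).

**Step 3: little is published.** At stage $i$, at most $\overline W_{i-1}(v,z)/\theta_i$ addresses are heavy for $(v,z)$. This has mean $1/\theta_i$. For $j<R$, (1) then bounds the expected length of $D_j$ by
$$\sum_{i=1}^{j}(\rho_iS+LN_i/\theta_i)\le4wN_{j+1}/B.$$
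Hence
$$H(D_j)\le16w^2N_{j+1}/B=\delta^2N_{j+1}.\tag{3}$$

**Step 4: the view does not predict $d$.** Let $\mathbb P^*$ be the probability measure with density $W_R(\lambda,y)$. By the martingale property, it leaves the law of $(T,\kappa,M,\lambda,y)$ unchanged. In particular, it preserves the success probability.

Let $j<R$, and let $\Phi(V_j,v_j,y,d)\in[0,1]$. Let $\overline\Phi$ be the average of $\Phi$ over its last argument in $I_{v_j}$. We claim that
$$|\mathbb E^*\Phi-\mathbb E^*\overline\Phi|\le4\delta.\tag{4}$$
Define
$$\Gamma(z)=\mathbb E_{y\sqsupseteq z}\big[W_j(v_j,y)\,\Phi(V_j,v_j,y,\operatorname{depth}z)\big].$$
This is a function of $(V_j,v_j,z)$. The martingale property gives $\mathbb E^*\Phi=\mathbb E\,\Gamma(x_\lambda)$.

Let $x'$ be an independent completion of $x_{v_j}$ to a uniform depth in $I_{v_j}$. The subtrees rooted on level $j+1$ are independent given the coins, the samples and levels $0,\dots,j$. By Lemma 4(i) and (3), the laws of $(V_j,v_j,x_\lambda)$ and $(V_j,v_j,x')$ are within $\delta$.

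So the expectations of $\min(\Gamma,1)$ at $x_\lambda$ and at $x'$ differ by at most $\delta$. Also,
$$0\le\Gamma(z)-\min(\Gamma(z),1)\le|\overline W_j(v_j,z)-1|.$$
Both $x_\lambda$ and $x'$ are chosen independently of the samples, so (2) applies to both. Therefore
$$|\mathbb E^*\Phi-\mathbb E\,\Gamma(x')|\le2\delta.$$

A completion of $x'$ is a completion of $x_{v_j}$ that is independent of the depth of $x'$. Thus $\mathbb E\,\Gamma(x')$ is the same for $\Phi$ and for $\overline\Phi$. This proves (4).

**Step 5: counting wrong guesses.** Call stage $j$ a *miss* if $\gamma_j(v_{j-1},y)\notin I_{v_j}$. Suppose that the algorithm succeeds and that $W_R(\lambda,y)>0$. At a miss we have $a_{j-1}(y)\neq\bot$, since otherwise the guess would be $d\in I_{v_j}$. There are two cases.

- If the guess is below $I_{v_j}$, then $a_{j-1}(y)$ is published as a heavy address.
- If the guess is above $I_{v_j}$, then positivity of the weight gives $a_{j-1}(y)\in X_j$.

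Each miss thus places a probed address in $C_j\setminus C_{j-1}$. Under $\mathbb P^*$, success therefore implies at most $t$ misses.

Let $k_j$ count the misses in the first $j$ stages, and put $\psi_j(k)=\Pr[k+\mathrm{Bin}(R-j,1-1/h)\le t]$. Both $k_j$ and the next guess are determined by $(V_j,v_j,y)$. The interval $I_{v_{j+1}}$ is the part of $I_{v_j}$ containing $d$. If $d$ were uniform in $I_{v_j}$, the next guess would miss with probability at least $1-1/h$. Since $\psi_{j+1}$ is nonincreasing, (4) gives
$$\mathbb E^*\psi_{j+1}(k_{j+1})\le\mathbb E^*\psi_j(k_j)+4\delta.$$
Hence $\mathbb P^*[k_R\le t]\le\beta(h,R,t)+4R\delta\le\beta(h,R,t)+w^{-3}$. ∎

### Attaching hints to cells

Consider any algorithm making at most $t\le w$ probes. Fix its coins and memory, and let $Q(y)$ be the set of addresses probed on input $y$. Put
$$\pi(c\mid z)=\Pr_{y\sqsupseteq z}[c\in Q(y)].$$
Call $c$ *likely for $z$* if $\pi(c\mid z)\ge w^{-9}$.

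**Lemma 6.** Let $T$ be an $(h,R,A)$-forest with $A\ge2w^{40}$, independent of the coins. Let $U$ determine the coins and a memory with $w$-bit cells, of which at most $S/2$ are nonblank in expectation. Suppose the leaf labels are independent given $U$.

Then there is a set $P$ of at most $w^{12}N_R$ addresses, determined by $U$, with the following property. For an independently chosen uniform leaf $\lambda$ and completion $y$ of $x_\lambda$,
$$\Pr[\text{some }c\in Q(y)\setminus P\text{ is likely for }x_\lambda]\le\beta(h,R,t)+2/w.$$

*Proof.* Put $\bar\pi(c)=\mathbb E[\pi(c\mid x_\lambda)\mid U]$ and $P=\{c:\bar\pi(c)\ge w^{-11}/N_R\}$. The size bound follows from $\sum_c\bar\pi(c)\le w$.

For each leaf, attach its depth as a hint to every cell outside $P$ that is likely for its label. Resolve conflicts arbitrarily. This changes at most $w^{10}N_R\le S/2$ cells, and a cell with its hint fits in $2w$ bits.

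Run the algorithm and output the first hint seen. If the event in the lemma occurs, the output is the depth of $x_\lambda$, unless some $c\in Q(y)\setminus P$ is likely for another leaf.

Given $U$, conditioning further on $(\lambda,y)$ does not affect the other labels. By Markov's inequality, a fixed $c\notin P$ is likely for one of them with probability at most $w^9N_R\bar\pi(c)<w^{-2}$. So the exception has probability at most $1/w$. Now apply Lemma 5. ∎

## 4. Proof of Theorem 1

Round $t_u$ up to an integer. Stop every query after $t=\lceil15t_q\rceil$ probes. By Markov's inequality, the error is now at most $0.4$. Put
$$\varepsilon=2^{-30}/t,\qquad m=100t_u+2,\qquad g=200t.$$
Hoeffding's inequality gives $\beta(2,g,t)\le \exp(-g/8)\le\varepsilon$.

We derive a contradiction from each of the assumptions
$$\text{(a)}\quad m^{2^g}\le w^{1/3},\qquad\qquad\text{(b)}\quad2^{(m-1)g}\le w^{1/3}.$$
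Their negations give the two parts of the theorem. Under either assumption, $t\le\log w$ and $t_u\le m\le w$.

Let $R=g$ in case (a), and $R=(m-1)g$ in case (b). Put
$$L=2^R,\qquad K=t^2/\varepsilon,\qquad A=w^{6K+45},\qquad b=\lceil\sqrt w\rceil.$$
We use a $(2,R,A)$-forest and epoch sizes $n_k=w^{6k+13}N_R$ for $k\in[K]$.

The quantity $\log(n_K/N_0)=O(2^RK\log w)$ is $o(\log^3w)$ in case (a) and $o(\sqrt w)$ in case (b). So we can choose $N_0\ge1$ with $4n_K\le n\le8n_K$. Then
$$nt_u\le S/2,\qquad (n/N_0)\,2^{-b}\le\varepsilon.\tag{5}$$

### 4.1 Keys and queries

Tags are written with $\lceil w/2\rceil$ bits, and symbols will be bit strings. Each query asks whether some key starts with a given bit string. This is a range-emptiness query.

The *skeleton* consists of levels $0,\dots,R-1$ of the forest. Given the skeleton, a *record* is generated as follows.

1. Choose a uniform node $v$ on level $R-1$ and a uniform $d\in I_v$. Complete $x_v$ to a prefix $x$ of depth $d-1$. The head of the record is $(v,d,x)$.
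2. Draw independent uniform bit strings $z_1,\dots,z_m$, with lengths specified below. These are the chunks.

The record's *key* is $xz_1\cdots z_m$, padded with zeros to $w$ bits.

To generate a *query of the record*, choose $e\in[m-1]$ uniformly. The *stem* is $xz_1\cdots z_e$, together with $e$. The query string is $xz_1\cdots z_e$ followed by an initial part of $z_{e+1}$. The details differ between the two cases.

**Case (a).** A symbol from $\Sigma_i$ is a uniform string of $e_i\,b\,m^{L-i}$ bits, where $e_i$ is uniform in $[m-1]$. Each chunk has $bm^{L-d}$ bits. Thus $z_1\cdots z_e$ has law $\Sigma_d$, and we regard the stem as a prefix of depth $d$.

Draw $e_{d+1},\dots,e_L$ independently, and cut symbols of the corresponding lengths from the start of $z_{e+1}$. They fit because $\sum_{i>d}(m-1)m^{L-i}<m^{L-d}$. The resulting query is a completion of the stem. Before padding, a key has at most $\lceil w/2\rceil+bm^L\le w$ bits.

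**Case (b).** All symbols are uniform $b$-bit strings. For $0\le e<m$, let $r_e$ be $d$ rounded up to a multiple of $2^{eg}$. The chunk $z_1$ is the symbol at position $d$. For $e\ge1$, the chunk $z_{e+1}$ consists of the symbols at positions $r_{e-1}+1,\dots,r_e$, and may be empty. The query includes all of $z_{e+1}$. Before padding, a key has $\lceil w/2\rceil+bL\le w$ bits.

In both cases the stem $s$ determines the conditional law of the query. We define $\pi(c\mid s)$ and "likely for $s$" using that law. A *fresh* query is a query of a new record, drawn independently given the skeleton.

**Lemma 7.** Let $U'$ determine the skeleton, the structure's coins, and a memory with at most $S/2$ nonblank cells in expectation. There is a set $P$ of at most $w^{13}N_R$ addresses, determined by $U'$, such that a fresh query probes an address outside $P$ that is likely for its stem with probability at most $2\varepsilon$.

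*Proof.* Add level $R$ to the skeleton using new randomness. In case (a), the label of a uniform leaf is a fresh stem, and Lemma 6 applies directly.

In case (b), fix $e$ and put $j=R-eg$. For each node $u$ on level $j+g$, independently choose a uniform leaf in its subtree and complete that leaf's label to depth $\max I_u$. Call the result $s_u$. The $s_u$ are independent given $U'$. For uniform $u$, the string $s_u$ is a fresh stem conditioned on $e$.

Now make three changes of viewpoint:

- include levels $0,\dots,j$ in the coins;
- regard each level-$j$ node $v$ as a tag, and remove $x_v$ from the labels below it;
- group the symbols into blocks of $2^{(e-1)g}$.

Levels $j,\dots,j+g$, with leaf labels $s_u$, then form a $(2,g,A')$-forest independent of the coins, where $A'=A^{2^{(e-1)g}}$. Its space parameter is $A'N_{j+g}/w^{30}=S$. Its words, with $x_v$ restored, are the queries for this value of $e$.

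Lemma 6 gives a set $P_e$ for which the probability is at most $\beta(2,g,t)+2/w\le2\varepsilon$. Take $P=\bigcup_eP_e$. ∎

### 4.2 Choosing an epoch

Draw $n$ independent records given the skeleton, and insert their keys in order, skipping duplicates. Stop after $\tau$ records, where $\tau$ is a uniform integer in $(n/2,n]$. Let $M$ be the resulting memory. The initial memory counts as blank.

Going backwards from $\tau$, form consecutive epochs of $n_1,n_2,\dots,n_K$ records. Each position lies in epoch $k$ with probability at most $2n_k/n$. So epoch $k$ makes at most $2t_un_k$ writes in expectation.

The sets of cells last written in the different epochs are disjoint. Hence for some $k$, a fresh query on $M$ probes a cell last written in epoch $k$ with probability at most $t/K=\varepsilon/t$. Fix this $k$. Let $G$ be the set of addresses last written in epoch $k$, and put $\mu=2t_un_k\ge\mathbb E|G|$.

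Draw two auxiliary objects, independently of everything else:

- a set $X$ containing each address independently with probability $w^{-6}$;
- a uniformly random function $\varphi$ from addresses to $[F]$, where $F=\mu t/\varepsilon$.

Let $U$ consist of the coins, $\tau$, the skeleton, the records before epoch $k$, $X$ and $\varphi$. The records of epoch $k$ are independent given $U$.

Let $Z$ list the cells written after epoch $k$, with their final contents. Let $M'$ be the memory just before epoch $k$, overwritten with $Z$. Then $(U,Z)$ determines $M'$, and $M'$ agrees with $M$ outside $G$.

From now on, $Q$ and $\pi$ refer to $M'$. Say that a query $y$ *hits* if $Q(y)\cap G\ne\emptyset$. The runs on $M$ and $M'$ coincide until they first probe $G$. So a fresh query satisfies
$$\Pr[y\text{ hits}]\le\varepsilon/t,\qquad\mathbb E|Q(y)\cap G|\le\varepsilon.\tag{6}$$

By (5), we can take $P$ from Lemma 7 with $U'=(U,Z)$. Put $D=(Z,\,G\cap P,\,G\cap X)$. The lists $Z$ and $G\cap X$ have expected length $O(n_k/w^5)$, and $|P|\le n_k/w^6$. Therefore
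$$H(D\mid U)=O(n_k/w^4).\tag{7}$$

We compare fresh queries with two other kinds.

- A *real* query is a query of a uniformly chosen record of epoch $k$.
- A *mixed* query is generated in the same way, except that $z_{e+1}$ is redrawn.

Applied to a fresh record, either procedure produces a fresh query. So Lemma 4(i) and (7) give the following.

> **Transfer.** The expectation of any $[0,1]$-valued function of $(U,D,\text{stem},\text{query})$ changes by at most $\varepsilon$ when a real or mixed query is replaced by a fresh one.

### 4.3 Real queries hit often

A fresh query has a uniform tag and contains the chunk $z_1$, which has at least $b$ new random bits. By (5), its range is nonempty with probability at most $\varepsilon$.

By (6), its answer on $M'$ is "nonempty" with probability at most $0.4+2\varepsilon$. By Transfer, the corresponding probability for a real query is at most $0.4+3\varepsilon$.

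A real query is a prefix of an inserted key, so its answer on $M$ is "nonempty" with probability at least $0.6$. The answers on $M$ and $M'$ can differ only if the query hits. Hence
$$\Pr[\text{a real query hits}]\ge0.2-3\varepsilon\ge0.1.\tag{8}$$

### 4.4 Mixed queries hit rarely

We split the addresses in $Q(y)\cap G$ into three classes.

*Addresses in $P$.* The event that $Q(y)$ meets $G\cap P$ is determined by $(U,D,y)$. By (6) and Transfer, it has probability at most $2\varepsilon$.

*Addresses outside $P$ that are likely for the stem.* By Lemma 7 and Transfer, a mixed query probes such an address with probability at most $3\varepsilon$.

*Addresses that are not likely for the stem.* Define
$$f(s)=\sum_{\substack{c\in G\\ \pi(c\mid s)<w^{-9}}}\pi(c\mid s),\qquad \hat f(s)=w^6\sum_{\substack{c\in G\cap X\\ \pi(c\mid s)<w^{-9}}}\pi(c\mid s).$$
A mixed query extends its stem $s$ with new randomness. So it probes an address of $G$ in this class with probability at most $\mathbb E\min(1,f(s))$.

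The sample $X$ is independent of the coins, $M'$, $G$ and the stem. Given these, $\hat f(s)$ has mean $f(s)$ and variance at most $w^6w^{-9}t\le w^{-2}$. Moreover, $\hat f$ is determined by $(U,D)$. Writing $s'$ for a fresh stem, we obtain
$$\mathbb E\min(1,f(s))\le\mathbb E\min(1,\hat f(s))+\varepsilon\le\mathbb E\hat f(s')+2\varepsilon=\mathbb Ef(s')+2\varepsilon\le3\varepsilon.$$
The second inequality is Transfer, and the last is (6).

Adding the three classes gives
$$\Pr[\text{a mixed query hits}]\le8\varepsilon.\tag{9}$$

### 4.5 The contradiction

Consider the event that $\varphi(Q(y))$ meets $\varphi(G)$. By (8), its probability for a real query is $p\ge0.1$. By (9) and the independence of $\varphi$, its probability for a mixed query is
$$q\le8\varepsilon+t\mu/F=9\varepsilon.$$

This event is determined by $U$, the query and $D'=(Z,\varphi(G))$. Since $3t\le1/\varepsilon$,
$$H(D'\mid U)\le O(n_k/w^4)+\mu\log(3t/\varepsilon)\le5t_un_k\log(1/\varepsilon).$$

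Real and mixed queries differ exactly by the redrawing in Lemma 4(ii). That lemma and data processing give
$$\frac{5t_u\log(1/\varepsilon)}{m-1}\ \ge\ p\log\frac1q-1\ \ge\ 0.1\log\frac1{9\varepsilon}-1\ \ge\ 0.05\log\frac1\varepsilon,$$
where the last step uses $\log(1/\varepsilon)\ge30$. Thus $m-1\le100t_u$, contradicting the choice of $m$. ∎

## 5. Proof of Theorem 2

In the static lower bounds, the generated keys and queries get a leading 0. We pad the set to size $n$ with dummy keys that start with 1.

**Lower bound.** Put
$$a=\lceil8/\eta\rceil,\quad c=\frac{\eta}{8a},\quad h=2^a,\quad R=\Big\lfloor\frac{(1-\eta/4)\log w}{a}\Big\rfloor,\quad A=w^{32}.$$
Take an $(h,R,A)$-forest $T$ whose symbols are uniform strings of $b=\lfloor w/(3L)\rfloor\ge w^{\eta/4}/4$ bits.

Each tree has $N'=A^{2^R-1}$ leaves. Since $2^R\le w^{\eta/8}$, the number $\log N'$ is both $o(b)$ and $o(\log n)$. Take $N_0=\lfloor n/N'\rfloor$. Words, including their tags, fit in $w-1$ bits.

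Call a tree *good* if no leaf's label is a prefix of another leaf's label. The last symbol of each leaf label is independent of all other labels. So a tree fails to be good with probability at most $N'^2\,2^{-b}=o(1)$. With probability $1-o(1)$, the good trees have $n'=(1-o(1))n$ leaves in total.

The input consists of one independent completion for each of these leaves, padded with zeros, together with the dummy keys. The rank of each leaf's key is determined by $T$. So a table determined by $T$ translates ranks into depths with one probe.

Fix $T$ and the coins, and let the MMPHF make at most $t\le c\log w$ probes. For a candidate index $I$ of at most $n\log w$ bits, let $p_\lambda(I)$ be the probability that a completion of $x_\lambda$ is assigned the rank belonging to $\lambda$. Set $p_\lambda(I)=0$ outside the good trees. Let $p$ be the maximum over $I$ of the average of $p_\lambda(I)$ over all leaves.

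Apply Lemma 5 to the maximizing index together with the table. They occupy $O(n)\le S$ cells. Using $\beta(h,R,t+1)\le2^Rh^{-(R-t-1)}$, we get
$$\mathbb E\,p\le\gamma:=2^Rh^{-(R-t-1)}+w^{-3}=O(w^{-1+\eta/2}).$$

With probability $1-o(1)$ over $T$ and the coins, we have both $p\le\gamma\log w$ and $n'=(1-o(1))n$. In that case, by independence and the AM–GM inequality, a fixed index is correct on all the keys with probability at most
$$(pN_R/n')^{n'}\le(2\gamma\log w)^{n'}=2^{-(1-\eta/2-o(1))\,n\log w}.$$
By a union bound, with probability $1-o(1)$ no index of at most $(1-3\eta/4)n\log w$ bits is correct. The expected size is therefore at least $(1-\eta)n\log w$.

**Upper bound.** This is a routine variant of [3]. We use *retrieval*: an $r$-bit function on $n$ keys can be stored in $rn+O(n)$ bits with constant evaluation time, returning arbitrary values on other inputs (see [4, §2]).

Split the sorted keys into buckets of $\lceil\log w\rceil$ keys, with the last bucket absorbing the remainder. For each key, store by retrieval its offset in its bucket and the length of the bucket's longest common prefix $x$. This takes $n\log w+O(n\log\log w)$ bits.

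The $w$-bit string $x10\cdots0$ lies between the first and last keys of its bucket, so these strings increase with the bucket number. Index them with the constant-time MMPHF of [3], using $O(n)$ further bits. A query recovers $x$, then its bucket number, then its rank. ∎

## 6. Proof of Theorem 3

**Lower bound.** Use the records of case (a) in §4.1, with $m=\lceil s\rceil^2$ and $A=w^{32}$. Let $R$ be the largest integer with $m^{2^R}\le w^{1/3}$. Then $R=\log(\log w/\log s)-O(1)$, and we may assume that $R$ exceeds a large constant. Each tree has $2^{O(\log^2w)}$ leaves, so we can choose $N_0$ with $n/2\le N_R\le n$.

For each of the $N_R$ leaf positions, independently draw a record whose node $v$ is that leaf's parent, and also draw a value $e$. The resulting stems are the leaf labels of a $(2,R,A)$-forest.

Build the index on the keys of these records, and add a table mapping the rank of each key to the depth $d$ of its record. Together they have entropy $O(ns)$, occupy $O(n)\le S$ cells, and do not depend on the values $e$.

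With probability $1-o(1)$, the real query of a uniform record is a prefix of no other key, because it contains $z_1$. So a $t$-probe search followed by one table probe finds $d$ with probability $1-o(1)$.

By Lemma 4(ii) and Pinsker's inequality, redrawing $z_{e+1}$ changes this probability by $O(\sqrt{s/m})=o(1)$. The query is then an independent completion of a uniform leaf label. Lemma 5 gives $\beta(2,R,t+1)\ge1-o(1)$, so $t+1\ge R/2$.

**Upper bound.** We combine the hints of [5] with the binary search over scales of [8].

In the compacted trie of the keys, the *extent* of a node is the longest common prefix of the keys below it. Its *name* is its parent's extent followed by the branching bit. The root's name is empty. A valid query $p$ lies between the name and the extent of a unique node $\alpha$.

A range locator maps names to rank intervals in constant time, using $O(n\log w)$ bits [4, §4]. So it suffices to find the length of the name of $\alpha$.

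Let $\Delta=\Theta(\sqrt s)$ be a power of two, and put $k=\lceil\log_\Delta(w+1)\rceil$. For each node and each $j\in[k]$, select the strings between its name and its extent whose length

- is a multiple of $\Delta^{j-1}$, and
- is within $\Delta^j$ of the length of the name or of the extent.

Store by retrieval the length of the node's name as a hint for each selected string. This takes $O(nk\Delta\log w)=O(ns)$ bits.

For $0\le j\le k$, let $p_j$ be the longest prefix of $p$ whose length is a multiple of $\Delta^j$. Call $j$ *branching* if some internal node's extent extends $p_j$ and is shorter than $|p_j|+\Delta^j$. If $j<k$ is branching, then so is $j+1$. Also, $k$ is branching.

Testing whether $j$ is branching means testing whether $p_j$ belongs to a fixed set of fewer than $n$ strings. We are promised that $p_j$ is one of the at most $n(w+1)$ prefixes of keys. A relative dictionary performs this test in constant time with $O(n\log w)$ bits [3; 4, §2]. With one dictionary for each $j$, binary search finds the least branching $j$ in time $O(1+\log k)$.

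If $j=0$, then $p$ is the extent of $\alpha$ and has a hint.

Otherwise $j-1$ is not branching, so $p_{j-1}$ extends the name of $\alpha$. Since $j$ is branching, either the name of $\alpha$ is longer than $p_j$, or its extent is shorter than $|p_j|+\Delta^j$. In both cases $p_{j-1}$ was selected for $\alpha$, and its hint is the required length. ∎
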